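# Tensor products and braidings for 2-representations of categorified quantum $\mathfrak{sl}_m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the tensor product of two arbitrary finitary graded 2-representations of categorified quantum $\mathfrak{sl}_m$. It is again finitary, its morphism spaces are given by an explicit formula, and the Chevalley functors act on it by a lift of the coproduct. On simple 2-representations it recovers Webster's tensor product algebras. After passing to complexes, it makes the polynomial 2-representations of categorified quantum $\mathfrak{gl}_m$ into a braided monoidal $(\infty,2)$-category. The construction uses categorical Howe duality to turn tensor products into parabolic induction.

## 1. Introduction

### 1.1. Categorified quantum groups and tensor products

Quantum link invariants exist because representations of a quantum group can be tensored and braided. Crane and Frenkel [CF] proposed that 2-representations of a categorified quantum group should have the same structure, and that it should lead to invariants in dimension four. See [Wd] for a recent account of this program.

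The categorified quantum groups were constructed in [CR, KL, Ro2]. Lauda, Queffelec and Rose [LQR] showed that they contain the foams and crossing complexes of Khovanov homology. The tensor product has been harder to find. The coproduct sends $E_i$ to a sum of two terms, but the direct sum of the two corresponding functors on $\mathcal A\boxtimes\mathcal B$ does not carry the required nilHecke action. The underlying category has to change.

### 1.2. Earlier constructions

Tensor products of *simple* 2-representations were categorified using category $\mathcal O$ [BFK, Su] and, in all types, by Webster [We1]. Losev and Webster [LoW] characterized these categories axiomatically. Their input is a list of highest weights, so they do not provide an operation on 2-representations.

Rouquier has announced a general construction in an $A_\infty$ setting which, to our knowledge, is unpublished. Manion and Rouquier [MR] constructed the operation for the positive half of $\mathfrak{gl}(1|1)$. McMillan [Mc] constructed it for $\mathfrak{sl}_2$ when one factor is the two-dimensional simple 2-representation. Brundan, Savage and Webster [BSW] gave a coproduct for Heisenberg categories after inverting the differences of dots in the two factors.

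On the side of intertwiners, Liu, Mazel-Gee, Reutter, Stroppel and Wedrich [LMRSW] proved that complexes of Soergel bimodules form a braided monoidal $(\infty,2)$-category. Monoidal 2-categories of foams are constructed in [GMW].

### 1.3. Tensor products via Howe duality

In [CKL, LQR] the braiding for one quantum group is expressed through the quantum Weyl group of its Howe dual. We apply this idea to the tensor product itself. Schur–Weyl duality turns tensor products of polynomial representations into induction of Hecke modules [Ji]. Induction makes sense for categories acted on by Soergel bimodules; compare [MS].

For $m<n$, however, the Hecke category on $n$ strands contains more information than categorified $\mathfrak{gl}_m$ can see. We prove a Mackey theorem which shows that the relevant weight categories of an induced module depend only on the $\mathfrak{gl}_m$-actions on the factors. The same theorem describes these categories and the action on them.

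The result is explicit. An object of $\mathcal A\circledast\mathcal B$ is a summand of a sum of symbols $T\odot Z$, where $Z\in\mathcal A\boxtimes\mathcal B$ and $T$ is a singular Soergel bimodule. Morphisms are given by
$$\operatorname{Hom}(T\odot Z,\,T'\odot Z')=\operatorname{Hom}\big(Z,\ \Gamma(T^\vee T')\,Z'\big).$$
Here $T^\vee$ is the adjoint of $T$, and $\Gamma$ takes the part of a bimodule that commutes with the partially symmetric polynomials of the two factors.

### 1.4. A braided 2-category of 2-representations

We work over $\mathbb C$. A graded 2-representation is *finitary* if it has finitely many indecomposable objects up to shift and finite-dimensional graded morphism spaces. Polynomial 2-representations are defined in Section 2.3.

**Theorem A.** *The stable polynomial 2-representations of categorified quantum $\mathfrak{gl}_m$ form a braided monoidal $(\infty,2)$-category. The weight category $(\mathcal A\circledast\mathcal B)_\mu$ has a semiorthogonal decomposition into the categories $\mathcal A_{\mu'}\otimes\mathcal B_{\mu''}$ with $\mu'+\mu''=\mu$. The Chevalley functors act by exact triangles which lift*
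$$\Delta(E_i)=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes 1+K_i\otimes F_i.$$
*Tensor products of additive 2-representations are additive.*

**Theorem B.** *Any two finitary 2-representations $\mathcal A,\mathcal B$ of categorified quantum $\mathfrak{sl}_m$ have a finitary tensor product $\mathcal A\circledast\mathcal B$. It is well defined and associative up to equivalence, and*
$$K_0(\mathcal A\circledast\mathcal B)\cong K_0(\mathcal A)\otimes K_0(\mathcal B),\qquad K^b(\mathcal A\circledast\mathcal B)\simeq K^b(\mathcal B\circledast\mathcal A)$$
*equivariantly. Tensor products of the simple 2-representations are equivalent, after forgetting the grading, to Webster's categories.*

Theorem A is Theorem 3.5, and Theorem B combines it with Theorems 4.3 and 4.4.

The higher coherence of the braiding is inherited from [LMRSW]. We prove coherence for $\mathfrak{gl}_m$; for $\mathfrak{sl}_m$ we claim only the equivalences stated above. We do not treat duals or types other than $A$, and we do not compare our product with that of [Mc].

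## 2. Categorified quantum groups and Soergel bimodules

Additive categories are $\mathbb C$-linear and idempotent complete, and they carry a functor $q$ which raises degrees by one. We write $\operatorname{Hom}^\bullet$ for the sum of morphism spaces over all $q$-shifts and, for complexes, all homological shifts. The idempotent completed tensor product of additive categories is denoted by $\boxtimes$. Complexes *generate* a subcategory under shifts, cones and summands.

Suppose that idempotent complete stable subcategories $\mathcal C_x$, indexed by a finite poset, generate a category, and that $\operatorname{Hom}^\bullet(\mathcal C_x,\mathcal C_y)=0$ unless $y\le x$. This is a *semiorthogonal decomposition*. Every object then has a filtration with one subquotient in each $\mathcal C_x$, called its *$x$-component*. Smaller indices occur as subobjects, and taking a component is an exact functor.

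### 2.1. Singular Soergel bimodules

Let $R=\mathbb C[x_1,\dots,x_n]$ with $\deg x_i=2$. Compositions of $n$ may have zero parts. A composition $\mu$ has a Young subgroup $W_\mu\subset\mathfrak S_n$ and an invariant ring $R^\mu$. Let $\ell_\mu$ be the length of the longest element of $W_\mu$. We put $\omega=(1,\dots,1)$.

If $W_\nu\subset W_\mu$, the *merge* $\mathsf M^\nu_\mu$ is the $(R^\mu,R^\nu)$-bimodule $q^{\ell_\nu-\ell_\mu}R^\nu$. The *split* is $R^\nu$ as an $(R^\nu,R^\mu)$-bimodule. For $\nu=\omega$ we denote them by $\mathsf M_\mu$ and $\mathsf S_\mu$.

The 2-category $\mathcal S_n$ has the compositions of $n$ as objects. Its category $\mathcal S(\mu,\nu)$ of 1-morphisms $\nu\to\mu$ consists of summands of sums of shifts of composites of merges and splits. We use the following facts [So2, Wi].

- **(S1)** Merges and splits are biadjoint up to shift. Hence every 1-morphism, and every bounded complex of them, has both adjoints. We write $T^\vee$ for the right adjoint.
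- **(S2)** $\mathsf M_\mu\mathsf S_\mu$ is a nonzero sum of shifts of the identity of $\mu$.
- **(S3)** $\mathcal S(\omega,\omega)$ is the category of Soergel bimodules, built from $B_s=q^{-1}R\otimes_{R^s}R$. The bimodule $\mathsf S_\mu\mathsf M_\mu$ is built from the $B_s$ with $s\in W_\mu$.
- **(S4)** Each $\mathcal S(\mu,\nu)$ has finitely many indecomposables up to shift, and they are free as right modules.

### 2.2. Rouquier and Rickard complexes

Put $H_n=K^b\mathcal S(\omega,\omega)$. Let $\nabla_s=[\,qR\to B_s\,]$, with $B_s$ in homological degree zero. Let $\nabla_w$ be the product of these complexes along a reduced word for $w$. It is invertible and independent of the word [Ro1].

- **(R1)** For a Young subgroup $W$, the $\nabla_w$ with $w\in W$ generate the same subcategory $H(W)$ as the products of the $B_s$ with $s\in W$. The Bott–Samelson bimodule of a reduced word for $w$ maps to $\nabla_w$, with cone in the subcategory generated by the $\nabla_z$ with $z<w$.
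- **(R2)** $\operatorname{Hom}^\bullet(\nabla_x,\nabla_y)=0$ unless $y\le x$ in the Bruhat order. This is a consequence of the orthogonality of positive and negative Rouquier complexes [LiW].
- **(R3)** $\mathsf M_\mu\nabla_v\simeq q^{-\ell(v)}\mathsf M_\mu$ for $v\in W_\mu$.

Rickard complexes give invertible crossings $C_{a,b}\colon(a,b)\to(b,a)$; see [CR, CK], [LQR, §2.2] and, for bimodules, [HRW]. They satisfy the braid relations and slide past merges and splits. A symmetric polynomial in the variables of a strand acts homotopically at the two ends of that strand. We normalize so that $C_{1,1}=\nabla_s$ and the slides involve no shifts. Then
$$\mathsf M^{(b,a)}_{(a+b)}\,C_{a,b}\simeq q^{-ab}\,\mathsf M^{(a,b)}_{(a+b)}.\tag{2.1}$$

Suppose that $d\in\mathfrak S_n$ permutes the blocks of $\nu$, giving the composition $d\nu$. Let $C_d$ be the corresponding reduced product of crossings. The slides give
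$$C_d\,\mathsf M_\nu\simeq\mathsf M_{d\nu}\nabla_d.\tag{2.2}$$

### 2.3. Polynomial 2-representations

Let $\Lambda(m,n)$ be the set of compositions of $n$ with $m$ parts. The *Schur 2-category* $\mathcal S[m,n]$ is the full sub-2-category of $\mathcal S_n$ on $\Lambda(m,n)$.

Let $\mathcal U$ be the categorified quantum group of $\mathfrak{sl}_m$. There is a 2-functor $\Phi_n\colon\mathcal U\to\mathcal S[m,n]$ [KL, MSV]. It sends a weight $\lambda$ to the composition $\mu$ with $\lambda_i=\mu_i-\mu_{i+1}$, and to zero if there is no such composition. The 1-morphism $\mathcal E_i$ splits one strand off the left of block $i+1$ and merges it into block $i$. The 1-morphism $\mathcal F_i$ moves a strand the other way. A dot acts by the variable of the moving strand.

**Definition 2.1.** An *additive polynomial 2-representation* of degree $n$ is a graded linear 2-functor from $\mathcal S[m,n]$ to additive categories. We write $\mathcal A_\mu$ for its value at $\mu$.

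The ring $R^{(n)}$ of symmetric polynomials is central in $\mathcal S[m,n]$. Let $\mathcal S_0[m,n]$ be the quotient by its elements of positive degree. In Section 4 we need three known results.

- **(K1)** Every 1-morphism of $\mathcal S[m,n]$ is a summand of one in the image of $\Phi_n$. The 2-morphisms between 1-morphisms in the image are generated by those of $\mathcal U$ together with the polynomial rings $R^\mu$ [We2].
- **(K2)** Let $P_i(t)=\prod(1-xt)$, with $x$ running over the variables of block $i$. Up to signs, the bubbles of color $i$ map to the coefficients of $(P_i/P_{i+1})^{\pm1}$ [KL, §6].
- **(K3)** Fix a degree and two parallel 1-morphisms of $\mathcal U$. For all large $n$ in the appropriate class modulo $m$, the 2-functor $\mathcal U\to\mathcal S_0[m,n]$ is injective on 2-morphisms of that degree between them. This is proved in [KL, §6.4] for the action on cohomology rings of flag varieties, which factors through $\mathcal S_0[m,n]$.

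### 2.4. Stable 2-representations

Let $\mathcal V$ be the symmetric monoidal $\infty$-category of small, idempotent complete, stable, $\mathbb C$-linear categories with a grading shift. The functor $K^b$ takes $\boxtimes$ to the tensor product $\otimes$ of $\mathcal V$ [LMRSW].

A *stable polynomial 2-representation* is a family, indexed by $n$, of $\mathcal V$-enriched functors $K^b\mathcal S[m,n]\to\mathcal V$. These form a $\mathcal V$-enriched category $\mathbf{Rep}_m$. An additive 2-representation $\mathcal A$ gives the stable one $K^b\mathcal A$.

The main theorem of [LMRSW] concerns the $\mathcal V$-enriched category with objects $n\ge0$ and endomorphism categories $H_n$. It says that juxtaposition extends to an $\mathbb E_2$-monoidal structure, in which two strands are braided by a Rouquier complex. By Day convolution [Hi, RZ], the category
$$\mathbf{Rep}_\infty=\prod_{n\ge0}\operatorname{Mod}_{H_n}(\mathcal V)$$
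is then $\mathbb E_2$-monoidal and $\mathcal V$-linear. Its product $*$ preserves colimits in each variable. On modules of degrees $a$ and $b$ it is extension of scalars along $H_a\otimes H_b\to H_{a+b}$.

We will use the following property of rigid monoidal categories $H$ [GR, Ch. 1, §9]. If a functor of right $H$-modules has a right adjoint, then the adjoint is also $H$-linear. The adjunction therefore persists after tensoring over $H$ with any left module.

**Lemma 2.2.** *Evaluation at $\omega$ is an equivalence from $K^b\mathcal S_n$-modules to $H_n$-modules. Under this equivalence, restriction to the objects $\Lambda(m,n)$ defines a localization functor $e_m\colon\mathbf{Rep}_\infty\to\mathbf{Rep}_m$.*

*Proof.* Evaluation has a fully faithful left adjoint, given by Kan extension. We must show that for a $K^b\mathcal S_n$-module $\mathcal A$ the counit
$$K^b\mathcal S(\mu,\omega)\otimes_{H_n}\mathcal A_\omega\to\mathcal A_\mu$$
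is an equivalence.

For $T\in K^b\mathcal S(\mu,\omega)$, the functor $X\mapsto TX$ on $H_n$ has right adjoint $Y\mapsto T^\vee Y$. Hence
$$\operatorname{Hom}(T\otimes Z,T'\otimes Z')=\operatorname{Hom}(Z,T^\vee T'Z')=\operatorname{Hom}(TZ,T'Z').$$
So the counit is fully faithful. It is essentially surjective by (S2).

Finally, restriction to a full enriched subcategory has a fully faithful right adjoint, again given by Kan extension. ∎

## 3. Induction and tensor products

Fix $\mathbf n=(n_1,\dots,n_r)$ with sum $n$. A *tuple* is a list $\nu=(\nu^1,\dots,\nu^r)$ in which $\nu^j$ is a composition of $n_j$. We identify it with its concatenation. For tuples $\nu$ and $\rho$, juxtaposition embeds
$$\mathcal S_{\mathbf n}(\nu,\rho):=\mathcal S(\nu^1,\rho^1)\boxtimes\dots\boxtimes\mathcal S(\nu^r,\rho^r)$$
as a full subcategory of $\mathcal S(\nu,\rho)$. We call its objects *block diagonal*. Put
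$$H_{\mathbf n}=H(W_{\mathbf n})=H_{n_1}\otimes\dots\otimes H_{n_r}.$$
We say that a complex *is a bimodule* if it is homotopy equivalent to a complex concentrated in degree zero. Bimodules are closed under summands and extensions, since all extensions between them split.

### 3.1. Restriction to a Young subgroup

Let $X_{\mathbf n}$ be the set of shortest representatives of the cosets $wW_{\mathbf n}$.

**Lemma 3.1.**

1. *The subcategories $\nabla_xH_{\mathbf n}$, for $x\in X_{\mathbf n}$, form a semiorthogonal decomposition of $H_n$.*
2. *Let $B$ be a Soergel bimodule and $y\in X_{\mathbf n}$. Then each component of $B\nabla_y$ has the form $\nabla_xU$, where $U$ is a block diagonal bimodule.*

*Proof.* The category $\nabla_xH_{\mathbf n}$ is generated by the $\nabla_{xu}$ with $u\in W_{\mathbf n}$. The projection $\mathfrak S_n\to X_{\mathbf n}$ preserves the Bruhat order, so (1) follows from (R1) and (R2).

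Call a complex *good* if its components are as in (2). Good complexes are closed under extensions, summands and right composition with block diagonal bimodules. By induction it suffices to show that $B_s\nabla_x$ is good for $x\in X_{\mathbf n}$. There are three cases.

- If $sx>x$ and $sx\in X_{\mathbf n}$, use the triangle $q\nabla_x\to B_s\nabla_x\to\nabla_{sx}$.
- If $sx<x$, then $sx\in X_{\mathbf n}$. By (R3) we have $B_s\nabla_x\simeq q^{-1}B_s\nabla_{sx}$, and the first case applies.
- Otherwise $sx=xt>x$ for a simple reflection $t\in W_{\mathbf n}$. Sliding a merge and a split gives $B_s\nabla_x\simeq\nabla_xB_t$. ∎

**Lemma 3.2.** *The inclusion $\mathcal S_{\mathbf n}(\nu,\rho)\subset\mathcal S(\nu,\rho)$ has a right adjoint, given by*
$$\Gamma(T)=\{t\in T:\ ft=tf\text{ for all }f\in R^{\mathbf n}\}.$$
*For block diagonal $U$ and $V$ we have $\Gamma(UTV)\cong U\,\Gamma(T)\,V$.*

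*Proof.* For $\nu=\rho=\omega$, the right adjoint is the component at $x=1$. It is a bimodule by Lemma 3.1.

Adjoints of block diagonal bimodules are block diagonal. So if $\Gamma(T)$ represents $\operatorname{Hom}(-,T)$ on block diagonal bimodules, then $U\Gamma(T)V$ represents $\operatorname{Hom}(-,UTV)$. By (S2), any $T$ is a summand of some $\mathsf M_\nu B\mathsf S_\rho$. The adjoint therefore exists in general.

The formula for $\Gamma(T)$ follows by taking morphisms from the block diagonal bimodule $R^\nu\otimes_{R^{\mathbf n}}R^\rho$. ∎

We apply $\Gamma$ to complexes termwise. It remains right adjoint to the inclusion.

### 3.2. The Mackey decomposition

Let $\mu\in\Lambda(m,n)$. A *splitting* of $\mu$ is a tuple $\sigma$ with $\sigma^j\in\Lambda(m,n_j)$ and $\sum_j\sigma^j=\mu$. Its *interleaving* is the refinement
$$\bar\sigma=(\sigma^1_1,\dots,\sigma^r_1,\ \sigma^1_2,\dots,\sigma^r_2,\ \dots)$$
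of $\mu$. Let $d_\sigma$ be the block permutation taking $\sigma$ to $\bar\sigma$.

The $d_\sigma$ are the shortest representatives of the double cosets $W_\mu\backslash\mathfrak S_n/W_{\mathbf n}$, and
$$W_\mu\cap d_\sigma W_{\mathbf n}d_\sigma^{-1}=W_{\bar\sigma}.\tag{3.1}$$
We write $\tau\le\sigma$ if $d_\tau\le d_\sigma$. Equivalently, $\tau^1+\dots+\tau^j$ dominates $\sigma^1+\dots+\sigma^j$ for every $j$. Define
$$D_\sigma=\mathsf M^{\bar\sigma}_\mu\,C_{d_\sigma}\in K^b\mathcal S(\mu,\sigma).$$
By (2.2),
$$D_\sigma\mathsf M_\sigma\simeq\mathsf M_\mu\nabla_{d_\sigma}.\tag{3.2}$$

**Proposition 3.3.** *Let $\nu$ be a tuple.*

1. *We have $\Gamma(D_\sigma^\vee D_\tau)\simeq0$ unless $\tau\le\sigma$. The unit $\mathbf 1_\sigma\to\Gamma(D_\sigma^\vee D_\sigma)$ is an equivalence.*
2. *The subcategories $D_\sigma K^b\mathcal S_{\mathbf n}(\sigma,\nu)$ form a semiorthogonal decomposition of $K^b\mathcal S(\mu,\nu)$. Each component of a bimodule has the form $D_\sigma U$, where $U$ is a block diagonal bimodule.*
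3. *If $T\in\mathcal S(\mu,\nu)$, then $\Gamma(T^\vee D_\sigma)$ is a bimodule.*

*Proof.* (1) By adjunction and (S2), it suffices to compute morphisms $D_\sigma\mathsf M_\sigma U\to D_\tau\mathsf M_\tau V$ for $U,V\in H_{\mathbf n}$. By (3.2) these are given by
$$\operatorname{Hom}^\bullet\big(\nabla_{d_\sigma}U,\ \mathsf M_\mu^\vee\mathsf M_\mu\nabla_{d_\tau}V\big).$$
The bimodule $\mathsf M_\mu^\vee\mathsf M_\mu$ lies in $H(W_\mu)$. For $v\in W_\mu$ we have
$$\nabla_v\nabla_{d_\tau}V\simeq\nabla_{vd_\tau}V\in\nabla_yH_{\mathbf n},$$
where $y$ is the shortest element of $vd_\tau W_{\mathbf n}$. In particular $y\ge d_\tau$. By Lemma 3.1, a nonzero morphism forces $y\le d_\sigma$, and so $\tau\le\sigma$.

Now let $\tau=\sigma$ and $d=d_\sigma$. Since $C_d$ is invertible, we must show that $\mathsf M^{\bar\sigma}_\mu$ is fully faithful on the objects $\mathsf M_{\bar\sigma}\nabla_dU$. Its unit induces a map
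$$\mathsf M_{\bar\sigma}^\vee\mathsf M_{\bar\sigma}\to\mathsf M_\mu^\vee\mathsf M_\mu.$$
Let $Q\in H(W_\mu)$ be the cone. We need $\operatorname{Hom}^\bullet(\nabla_dU,Q\nabla_dV)=0$.

Let $B$ be a Soergel bimodule for $W_{\bar\sigma}$. The left and right actions of $R^{\bar\sigma}$ agree on $B$ and on $R$. Hence every right $R$-linear map $B\to R$ is also left $R^{\bar\sigma}$-linear. It follows that
$$\operatorname{Hom}^\bullet(\mathsf M_{\bar\sigma}B,\mathsf M_{\bar\sigma})\to\operatorname{Hom}^\bullet(\mathsf M_\mu B,\mathsf M_\mu)$$
is bijective, that is, $\operatorname{Hom}^\bullet(B,Q)=0$.

The argument of Lemma 3.1(1), applied to $W_{\bar\sigma}\subset W_\mu$, now places $Q$ in the subcategory generated by the $\nabla_v$ with $v\in W_\mu\setminus W_{\bar\sigma}$. For such $v$, equation (3.1) gives $vd\notin dW_{\mathbf n}$. So the element $y$ above satisfies $y>d$, and the required vanishing follows from Lemma 3.1.

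(2) By (1), the functors $U\mapsto D_\sigma U$ are fully faithful and their images are semiorthogonal. Every $x\in X_{\mathbf n}$ has the form $vd_\sigma$ with $v\in W_\mu$ and lengths adding. By (R3) and (3.2),
$$\mathsf M_\mu\nabla_xU\simeq q^{-\ell(v)}D_\sigma\mathsf M_\sigma U.$$
Every bimodule in $\mathcal S(\mu,\nu)$ is a summand of some $\mathsf M_\mu B\mathsf S_\nu$. Both remaining claims follow by applying Lemma 3.1(2) to $B$.

(3) Up to shift, $\Gamma(T^\vee D_\sigma)$ is a summand of
$$\mathsf M_\nu\,\Gamma\big(\mathsf S_\nu T^\vee\mathsf M_\mu\nabla_{d_\sigma}\big)\,\mathsf S_\sigma.$$
This is a bimodule by Lemma 3.1(2). ∎

### 3.3. The coproduct

Let $r=2$. Write a splitting as $(\mu',\mu'')$, with corresponding $\mathfrak{sl}_m$-weights $\lambda'$ and $\lambda''$. Let $\alpha_i$ be the simple root which adds one to part $i$ and subtracts one from part $i+1$. Terms indexed by a sequence with a negative part are zero.

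**Proposition 3.4.** *There are exact triangles*
$$q^{-\lambda''_i}D_{(\mu'+\alpha_i,\mu'')}(\mathcal E_i\boxtimes\mathbf 1)\to\mathcal E_iD_{(\mu',\mu'')}\to D_{(\mu',\mu''+\alpha_i)}(\mathbf 1\boxtimes\mathcal E_i),$$
$$q^{\lambda'_i}D_{(\mu',\mu''-\alpha_i)}(\mathbf 1\boxtimes\mathcal F_i)\to\mathcal F_iD_{(\mu',\mu'')}\to D_{(\mu'-\alpha_i,\mu'')}(\mathcal F_i\boxtimes\mathbf 1).$$

*Proof.* We begin with a local triangle. Consider three 1-morphisms $(b,c)\to(1,b+c-1)$:

- $P$ merges the two blocks and then splits off one strand.
- $A$ splits one strand off the first block and merges what remains.
- $A'$ splits one strand off the second block, crosses it past the first block, and merges what remains.

We claim that there is a triangle
$$q^cA\to P\to A'.\tag{3.3}$$
This is clear if $b$ or $c$ is zero, so assume $b,c\ge1$.

Apply Proposition 3.3 with $\mathbf n=(b,c)$ and $\mu=(1,b+c-1)$. There are two splittings. Since $R^{(b)}$ and $R^{(c)}$ act centrally, the block diagonal bimodules with source $((b),(c))$ are sums of shifts of a single split. So the two pieces of the decomposition are generated by $A$ and by $A'$, and the second component of $P$ is a sum of shifts of $A'$.

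Let $f$ and $g$ be the monic polynomials whose roots are the variables of the first and second block. Then
$$P=q^{-bc}R^{(b,c)}[x]/(fg),\qquad A=q^{c-bc}R^{(b,c)}[x]/(f).$$
The annihilator of $f$ in $P$ is $gP$. Thus multiplication by $g$ gives a map $q^cA\to P$ which induces an isomorphism on $\operatorname{Hom}^\bullet(A,-)$. Its cone is therefore the second component of $P$.

As a complex of free right modules, this cone has graded Euler characteristic $q^{-bc}(1+q^2+\dots+q^{2c-2})$. So does $A'$, because $C_{b,1}$ has Euler characteristic $q^{-b}$ by (2.2). Hence the cone is $A'$, which proves (3.3).

The composite $\mathcal E_iD_{(\mu',\mu'')}$ contains a copy of $P$ with $(b,c)=(\mu'_{i+1},\mu''_{i+1})$. We substitute (3.3) and slide the split to the source.

In the term coming from $A'$, the moving strand travels next to the block $\mu''_i$. The merge with that block also slides to the source, and we obtain $D_{(\mu',\mu''+\alpha_i)}(\mathbf 1\boxtimes\mathcal E_i)$.

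In the term coming from $A$, the moving strand crosses the block $\mu''_i$ and is then merged with it. Removing this crossing by (2.1) contributes $q^{-\mu''_i}$. Sliding the merge with $\mu'_i$ to the source leaves $D_{(\mu'+\alpha_i,\mu'')}(\mathcal E_i\boxtimes\mathbf 1)$. The total shift is $q^{\mu''_{i+1}-\mu''_i}=q^{-\lambda''_i}$.

The triangle for $\mathcal F_i$ is the mirror image. ∎

For general $r$, the slides give
$$D_\sigma\simeq D_{(\sigma^1+\dots+\sigma^{r-1},\,\sigma^r)}\big(D_{(\sigma^1,\dots,\sigma^{r-1})}\boxtimes\mathbf 1\big).$$
By induction, $\mathcal E_iD_\sigma$ and $\mathcal F_iD_\sigma$ have $r$-step filtrations, with one subquotient for the action on each factor.

### 3.4. The tensor product

Let $\mathcal A^j$ be an $H_{n_j}$-module for each $j$, and extend it to all compositions by Lemma 2.2. For a tuple $\nu$ put
$$\mathcal A_\nu=\mathcal A^1_{\nu^1}\otimes\dots\otimes\mathcal A^r_{\nu^r}.$$
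Then
$$\mathcal A_\nu=K^b\mathcal S_{\mathbf n}(\nu,\omega)\otimes_{H_{\mathbf n}}\mathcal A_\omega,\qquad(\mathcal A^1*\dots*\mathcal A^r)_\mu=K^b\mathcal S(\mu,\omega)\otimes_{H_{\mathbf n}}\mathcal A_\omega.$$

Left composition with $T\in K^b\mathcal S(\mu,\nu)$ is right $H_{\mathbf n}$-linear. It therefore induces a functor
$$\mathcal A_\nu\to(\mathcal A^1*\dots*\mathcal A^r)_\mu,\qquad Z\mapsto T\odot Z.$$
We have $U(T\odot Z)=(UT)\odot Z$ for every 1-morphism $U$, and $(TV)\odot Z=T\odot VZ$ for block diagonal $V$.

Before tensoring, left composition with $T$ has the right adjoint $Y\mapsto\Gamma(T^\vee Y)$. This adjunction survives the tensor product. Using Lemma 3.2, we obtain an equivalence of morphism complexes
$$\operatorname{Hom}(T\odot Z,\,T'\odot Z')\simeq\operatorname{Hom}\big(Z,\ \Gamma(T^\vee T')Z'\big).\tag{3.4}$$
Composition is induced by the maps
$$\Gamma(T^\vee T')\,\Gamma(T'^\vee T'')\to\Gamma(T^\vee T'T'^\vee T'')\to\Gamma(T^\vee T'').$$

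**Theorem 3.5.** *The category $\mathbf{Rep}_m$ has a $\mathcal V$-linear $\mathbb E_2$-monoidal structure $\circledast$ for which $e_m$ is $\mathbb E_2$-monoidal. Let $\mathcal A^j\in\mathbf{Rep}_m$ have degree $n_j$, and put $\mathcal T=\mathcal A^1\circledast\dots\circledast\mathcal A^r$.*

1. *The functors $D_\sigma\odot-\colon\mathcal A_\sigma\to\mathcal T_\mu$ are fully faithful. Their images form a semiorthogonal decomposition indexed by the splittings of $\mu$.*
2. *The filtrations of Section 3.3 give filtrations of the functors $\mathcal E_i(D_\sigma\odot-)$ and $\mathcal F_i(D_\sigma\odot-)$.*
3. *If each $\mathcal A^j$ is $K^b$ of an additive 2-representation, then so is $\mathcal T$. Its additive part consists of the summands of sums of objects $T\odot Z$, where $T$ is a bimodule and $Z$ lies in the $\boxtimes$-product of the additive parts. The associators preserve additive parts.*
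4. *If these additive 2-representations are finitary, then so is their product. In this case $K_0(\mathcal T)\cong\bigotimes_jK_0(\mathcal A^j)$ as modules over the quantum group.*

*Proof.* First let the $\mathcal A^j$ be objects of $\mathbf{Rep}_\infty$. For $\mu\in\Lambda(m,n)$, the objects $D_\sigma\odot Z$ generate $(\mathcal A^1*\dots*\mathcal A^r)_\mu$ by Proposition 3.3(2). By (3.4), the morphisms between them are
$$\operatorname{Hom}\big(Z,\ \Gamma(D_\sigma^\vee D_\tau)Z'\big).$$
Every part $\sigma^j$ or $\tau^j$ of a splitting lies in $\Lambda(m,n_j)$. So this expression involves only the restrictions $e_m\mathcal A^j$.

Consequently, a morphism of modules that becomes an equivalence under $e_m$ still does so after convolution with any module, on either side. The same is true after tensoring with an object of $\mathcal V$. The localization $e_m$ is thus compatible with the monoidal structure and with the $\mathcal V$-action. By [Lu, Proposition 2.2.1.9], both descend to $\mathbf{Rep}_m$.

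Statement (1) now follows from (3.4) and Proposition 3.3(1). Statement (2) follows from Proposition 3.4.

For (3), consider the objects $T\odot Z$ with $T\in\mathcal S(\mu,\nu)$, with $\nu^j\in\Lambda(m,n_j)$, and with $Z$ in the additive part of $\mathcal A_\nu$. They generate $\mathcal T_\mu$, because each $D_\sigma$ is a bounded complex of such bimodules. By Lemma 3.2, $\Gamma(T^\vee T')$ is a bimodule. So (3.4) shows that the morphism complexes between these objects have cohomology only in degree zero. Hence $\mathcal T_\mu$ is $K^b$ of their additive, idempotent complete closure. This closure is preserved by $\mathcal S[m,n]$.

The additive part of any iterated binary product is contained in that of the $r$-fold product. Two generating additive subcategories without morphisms of positive degree are equal if one contains the other [AI, Theorem 2.18]. So the associators preserve additive parts.

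For (4), there are finitely many indecomposable $T$ and $Z$ up to shift, and the spaces (3.4) are finite-dimensional. For finitary categories over $\mathbb C$ we have $K_0(\mathcal A\boxtimes\mathcal B)=K_0(\mathcal A)\otimes K_0(\mathcal B)$. By (1), the map $[Z]\mapsto[D_\sigma\odot Z]$ is an isomorphism. By (2), it is equivariant for the coproduct in Theorem A. ∎

From now on we also write $\circledast$ for the product of additive 2-representations given by (3).

## 4. Applications

### 4.1. Finitary 2-representations of $\mathfrak{sl}_m$

A 2-representation of $\mathcal U$ is a direct sum over the cosets of the root lattice. We may therefore assume that its weights lie in a single coset. This coset determines the degree $n$ modulo $m$.

**Proposition 4.1.** *Let $\mathcal A$ be a finitary 2-representation of $\mathcal U$. For all large $n$ in the appropriate class modulo $m$, the action factors through an action of $\mathcal S_0[m,n]$. For a given $n$ the factorization is unique up to equivalence.*

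*Proof.* In $\mathcal S_0[m,n]$ we have $P_1\cdots P_m=1$. By (K2), each $P_i^m$ is then a series in the bubbles. Taking $m$-th roots, so is each $P_i$. By (K1), the 2-functor $\mathcal U\to\mathcal S_0[m,n]$ is locally full, and it is surjective on 1-morphisms up to summands. It remains to show that its kernel acts by zero when $n$ is large.

By adjunction, it suffices to consider elements $f\colon\mathbf 1_\lambda\to w$ of the kernel, where $\mathcal A_\lambda\ne0$. The commutation isomorphisms of $\mathcal U$ express $w$ as a summand of a sum of shifts of words
$$\mathcal F_{i_1}\cdots\mathcal F_{i_k}\,\mathcal E_{j_1}\cdots\mathcal E_{j_k}\mathbf 1_\lambda.$$
The kernel is an ideal, so we may assume that $w$ is such a word.

Since $\mathcal A$ has finitely many weights, only finitely many of these words act nontrivially. Since $\mathcal A$ is finitary, there is a bound $d$ such that every 2-morphism of degree greater than $d$ from $\mathbf 1_\lambda$ to one of these words acts by zero. Only finitely many degrees at most $d$ occur. By (K3), the kernel is zero in all of them once $n$ is large. ∎

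We call such an action a *lift* of $\mathcal A$. To compare lifts of different degrees we use the determinant 2-representation $\mathrm{Det}$, which has degree $m$.

To define it, take the quotient of $\mathcal S[m,m]$ by all objects other than $\omega$ and by the polynomials of positive degree. A bimodule that factors through another object has no shift of $R$ as a summand, while every indecomposable other than $R$ is a summand of such a bimodule. So the quotient is the category of graded vector spaces, placed in weight $\omega$. This is $\mathrm{Det}$.

**Proposition 4.2.** *Let $\mathcal A$ be an additive polynomial 2-representation. Then $\mathcal A\circledast\mathrm{Det}$ and $\mathrm{Det}\circledast\mathcal A$ are equivalent to $\mathcal A$ as 2-representations of $\mathcal U$.*

*Proof.* We treat the first product; the second is symmetric. Only the splittings $(\mu,\omega)$ contribute to Theorem 3.5(1). So $D_{(\mu,\omega)}\odot-$ identifies $K^b\mathcal A_\mu$ with the weight category at $\mu+\omega$, and all other weight categories vanish. By Proposition 3.3(2) and [AI, Theorem 2.18], it also identifies the additive parts.

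This identification is natural in $\mathcal A$. Apply it to the regular 2-representation, together with its commuting right action. The transported action of $\mathcal U$ is then given by a 2-functor $\Phi'\colon\mathcal U\to\mathcal S[m,n]$. Since $\circledast$ preserves colimits, $\Phi'$ describes the action on $\mathcal A\circledast\mathrm{Det}$ for every $\mathcal A$. We must show that $\Phi'\cong\Phi_n$.

By Brundan's theorem [Br], a 2-functor out of $\mathcal U$ is determined up to isomorphism by the images of the $\mathcal E_i$, their dots and their crossings. The $\mathcal E_i$ act by zero on $\mathrm{Det}$, whose $\mathfrak{sl}_m$-weight is zero. So Proposition 3.4 gives isomorphisms
$$\theta_{i,\mu}\colon\Phi'(\mathcal E_i\mathbf 1_\mu)\cong\Phi_n(\mathcal E_i\mathbf 1_\mu).$$

The dot on $\mathcal E_i$ is the difference between the left and right actions of the sum of the variables in block $i$. This sum slides through $D_{(\mu,\omega)}$, and the variables of $\mathrm{Det}$ act by zero. Hence the $\theta_{i,\mu}$ intertwine the dots.

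By (K1) and the spanning sets of [KL], the crossing $\tau_{ij}$ spans the 2-morphisms $\mathcal E_i\mathcal E_j\mathbf 1_\mu\to\mathcal E_j\mathcal E_i\mathbf 1_\mu$ of its degree. Thus
$$\Phi'(\tau_{ij})=c_{ij}(\mu)\,\Phi_n(\tau_{ij})$$
for some scalars $c_{ij}(\mu)$. The nilHecke relation allows us to take $c_{ii}=1$.

Let $Y$ be the cubical complex whose cubes are spanned by distinct simple roots and have all their vertices in $\Lambda(m,n)$. For $i\ne j$, the crossing $\tau_{ij}$ maps to zero under both 2-functors unless the corresponding square lies in $Y$.

On a square or a 3-cube of $Y$, compose the crossings that reverse the order of the strands with the opposite crossings. The result is a nonzero scalar times a product of differences of dots. This is nonzero, because the moving strands can come from different blocks. The quadratic relations therefore give $c_{ij}c_{ji}=1$ on each square. The braid relations for three distinct colors then say that $c$ is a 2-cocycle on $Y$ with values in $\mathbb C^\times$.

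In the coordinates $s_i=\mu_1+\dots+\mu_i$, the vertices of $Y$ are the integer points with
$$0\le s_1\le\dots\le s_{m-1}\le n.$$
Lowering $s_1,s_2,\dots$ to zero in turn contracts $Y$. So $c$ is a coboundary. After rescaling, the $\theta_{i,\mu}$ intertwine the crossings as well. ∎

**Theorem 4.3.** *Let $\mathcal A$ and $\mathcal B$ be finitary 2-representations of $\mathcal U$. Choose lifts, take their tensor product, and restrict it to $\mathcal U$. The resulting finitary 2-representation $\mathcal A\circledast\mathcal B$ is independent of the lifts, up to equivalence. The operation is associative up to equivalence, and $K^b(\mathcal A\circledast\mathcal B)\simeq K^b(\mathcal B\circledast\mathcal A)$.*

*Proof.* A symmetric polynomial in all the variables acts on $T\odot Z$ through its action on $Z$. So a product of lifts is again a lift.

By Propositions 4.1 and 4.2, raising the degree of the lift of $\mathcal A$ by $m$ replaces it by $\mathrm{Det}\circledast\mathcal A$. Raising the degree of the lift of $\mathcal B$ replaces it by $\mathcal B\circledast\mathrm{Det}$. By associativity and Proposition 4.2, neither change affects the restriction of the product to $\mathcal U$. The other claims follow from Theorem 3.5. ∎

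### 4.2. Comparing tensor product categorifications

For a dominant weight $\lambda$, let $\mathcal L(\lambda)$ be the category of graded projective modules over the cyclotomic KLR algebra. It is a finitary 2-representation which categorifies the irreducible module of highest weight $\lambda$ [KK, We1].

Losev and Webster [LoW] define a *tensor product categorification* to be an abelian category with a categorical action and a standardly stratified structure, subject to three conditions:

1. The strata are indexed by tuples of weights, in the inverse dominance order.
2. The associated graded category is the external product of the simple categorifications.
3. Applying $\mathcal E_i$ or $\mathcal F_i$ to a standardized object gives an object filtered by the standardizations of the actions on the individual factors.

They prove that any such category is equivariantly equivalent to the module category of Webster's algebra.

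**Theorem 4.4.** *Let $\mathcal T=\mathcal L(\lambda^1)\circledast\dots\circledast\mathcal L(\lambda^r)$. The category $\mathcal C$ of finite-dimensional ungraded $\mathcal T$-modules is a tensor product categorification, with the factors read from right to left. It is therefore equivalent to the module category of the corresponding Webster algebra.*

*Proof.* We regard modules as contravariant functors, so that $\mathcal T$ gives the projective objects of $\mathcal C$. Let $\mathcal G_\sigma$ be the $\boxtimes$-product of the weight categories at $\sigma$.

*Standard modules.* Fix $P\in\mathcal T_\mu$. By (3.4) and Proposition 3.3(3), the functor $Z\mapsto\operatorname{Hom}(P,D_\sigma\odot Z)$ is corepresented by an object $L_\sigma P$ of $\mathcal G_\sigma$. So
$$\Delta_\sigma(Y)=Y\circ L_\sigma$$
is an exact functor from $\mathcal G_\sigma$-modules to $\mathcal C$. For $Z\in\mathcal G_\sigma$, the complex $D_\sigma\odot Z$ is a projective resolution of $\Delta_\sigma Z$.

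By Theorem 3.5(1), $\operatorname{Ext}^*(\Delta_\sigma Z,\Delta_\tau Z')$ vanishes unless $\tau\le\sigma$. For $\tau=\sigma$ it equals $\operatorname{Hom}^\bullet(Z,Z')$, in cohomological degree zero. By Proposition 3.3(2), every projective is filtered by modules $\Delta_\sigma Z$, with the larger indices on top.

*Indecomposable projectives.* An indecomposable projective $P$ has a simple top. It therefore has a unique maximal component $\Delta_\sigma Z$, and $Z$ is indecomposable. The pair $(\sigma,Z)$ determines $P$, since $P$ is the projective cover of $\Delta_\sigma Z$. We write $P=P(\sigma,Z)$.

Every pair occurs. Indeed, let $B$ be the Bott–Samelson bimodule of a reduced word for $d_\sigma$. By (R1) and (3.2), the projective $\mathsf M_\mu B\mathsf S_\sigma\odot Z$ has $\sigma$-component $\Delta_\sigma(\mathsf M_\sigma\mathsf S_\sigma Z)$, and all its other components have smaller index.

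*The stratification.* Let $\mathcal C^{\ge\sigma}$ be the Serre subcategory generated by the tops of the $P(\tau,Z')$ with $\tau\ge\sigma$. The Ext vanishing shows that $\Delta_\sigma$ takes values in $\mathcal C^{\ge\sigma}$.

The kernel of $P(\sigma,Z)\to\Delta_\sigma Z$ is filtered by standard modules of smaller index, whose tops lie outside $\mathcal C^{\ge\sigma}$. Hence $\Delta_\sigma Z$ is the projective cover of its top in $\mathcal C^{\ge\sigma}$. It follows that $\mathcal C^{\ge\sigma}/\mathcal C^{>\sigma}$ is the category of $\mathcal G_\sigma$-modules, and that $\Delta_\sigma$ is left adjoint to the quotient functor.

Thus $\mathcal C$ is standardly stratified for the opposite of our order on splittings. This is the inverse dominance order when the factors are read from right to left. We have verified conditions 1 and 2.

Condition 3 holds for projective $\mathcal G_\sigma$-modules by Theorem 3.5(2). The filtrations are natural and all the functors involved are exact, so it holds for all modules. ∎

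### 4.3. The vector 2-representation and its braiding

There are two natural 2-representations of degree one. The weight categories of $\mathbb V=e_m(H_1)$ are complexes of free graded $\mathbb C[x]$-modules. Those of $V$ are graded vector spaces, with $x$ acting by zero.

Since $e_m$ is $\mathbb E_2$-monoidal,
$$(\mathbb V^{\circledast n})_\mu=K^b\mathcal S(\mu,\omega),$$
and the braid group acts by right composition with Rouquier complexes. These are the complexes from which Khovanov–Rozansky homology is built. Here they arise as the braiding in the 2-representation theory of $\mathfrak{gl}_m$.

For $V$ we take $\mathbf n=\omega$. Then $\Gamma(T^\vee T')=\operatorname{Hom}^\bullet(T,T')$, and (3.4) becomes
$$\operatorname{Hom}^\bullet(T\odot\mathbb C,\,T'\odot\mathbb C)=\operatorname{Hom}^\bullet(T,T')\otimes_R\mathbb C.$$
So $(V^{\circledast n})_\mu$ is the category of singular Soergel modules. By Soergel's theorem [So1], this is the category of graded projectives in a singular block of category $\mathcal O$ for $\mathfrak{gl}_n$. These are the categories used in [BFK, Su].

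For example, let $m=n=2$. The zero weight category of $V\boxtimes V$ is semisimple with two simple objects. That of $V\circledast V$ has two indecomposable objects, $R\odot\mathbb C$ and $B_s\odot\mathbb C$. The endomorphism algebra of their sum is the five-dimensional algebra of the principal block of category $\mathcal O$ for $\mathfrak{sl}_2$.
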